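\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\mc}{\mathcal}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\IR}{\mathrm{IR}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\rhobar}{\overline{\rho}}

\title{Finiteness of Hilbert eigenforms modulo prime powers}
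\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kiming, Rustom and Wiese conjectured that the eigenforms of a fixed level prime to $p$, with all weights taken together, have finitely many reductions modulo $p^m$. The question makes sense over any totally real field $F$.

We answer it positively for Hilbert newforms when $p$ is odd and unramified in $F$ and the residual representation satisfies the Taylor--Wiles hypotheses. More generally, we show that the lifts of such a representation which are unramified outside a fixed finite set and semistable at $p$ form a relatively compact set, with no restriction on their Hodge--Tate weights.

The proof studies the locus where the connection on the $(\varphi,\Gamma)$-module has maximal radius of convergence. It requires no genericity assumption at $p$ and does not use the $p$-adic Langlands correspondence.
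\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this article is the position of modular points in a Galois deformation space when the weight is allowed to grow. We first describe the problem in three settings. The results are stated in \S\ref{subsec:main}.

\subsection{Motivation from characters}

Let $p$ be an odd prime. The characters $1+p\ZZ_p\to\CC_p^\times$ form an open disc, and they have infinitely many reductions modulo $p$. The algebraic characters $x\mapsto x^k$ have only finitely many reductions modulo any $p^m$, because they lie in a compact subset of the disc.

This subset can be recognized by a convergence condition. If $\kappa$ belongs to any complete extension of $\QQ_p$, then
$$(1+s)^\kappa=\sum_{j\ge0}\binom{\kappa}{j}s^j$$
converges for all $|s|<1$ exactly when $\kappa\in\ZZ_p$. Thus a family of inequalities forces $\kappa$ into a locally compact field. Now the $(\varphi,\Gamma)$-module of a character of weight $\kappa$ carries a connection, whose horizontal section is $t^{-\kappa}$ for $t=\log(1+X)$. The condition says that this section converges on every disc which avoids the zeros of $t$. In this form it makes sense in rank two, where there is no formula for the algebraic points.

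\subsection{Motivation from modular forms}

Elliptic eigenforms of a fixed level give finitely many systems of Hecke eigenvalues in $\overline{\FF}_p$ (\cite{Joc82}). Kiming, Rustom and Wiese conjectured that, in level prime to $p$, the same is true modulo every power of $p$ (\cite[Conjectures 1 and 3]{KRW16}). They showed that this would follow from a positive answer to Buzzard's question on whether the $p$-adic coefficient fields have bounded degree (\cite[Question 4.4]{Buz05}).

Following an argument of Calegari, they also proved for $p\ge5$ that each reduction is an eigenvector modulo $p^m$ in a space of bounded weight. This does not give finiteness, since one such space can contain infinitely many eigensystems (\cite{CE04}). Finiteness is known for forms of a fixed slope (\cite{KRW16}) and for some small moduli in level one (\cite{Rus17}).

\begin{question}\label{q:main}
Let $F$ be a totally real field. Do the Hilbert newforms over $F$ of a fixed level, and of arbitrary weight, give finitely many systems of Hecke eigenvalues modulo $p^m$?
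\end{question}

\subsection{Motivation from deformation theory}

Fix a totally odd representation $\rhobar:G_{F,S}\to\GL_2(\overline{\FF}_p)$ satisfying the Taylor--Wiles hypotheses. Emerton, Gee, Pan and Zhu recently proved that its deformation rings with prescribed determinant and prescribed potentially semistable conditions of regular weight are finite over $\ZZ_p$ (\cite{EGPZ26}). Each weight therefore contributes a finite set of points. Question \ref{q:main} concerns the union of these sets.

Over $\QQ_p$, crystalline deformation rings of large weight have been studied by means of the ghost conjecture, for residual representations which are reducible and generic (\cite{LTXZ23,BBL26}). That method depends on the $p$-adic Langlands correspondence for $\GL_2(\QQ_p)$, so it is not available at a place of higher degree.

\subsection{The main results}\label{subsec:main}

Let $F$ be a totally real field in which the odd prime $p$ is unramified, and let $S$ be a finite set of places containing those above $p$ and $\infty$. We say that $\rhobar:G_{F,S}\to\GL_2(\overline{\FF}_p)$ satisfies (TW) if it is totally odd and its restriction to $G_{F(\zeta_p)}$ is irreducible. When $p=5$, we also exclude the case in which the projective image is $\mathrm{PGL}_2(\FF_5)$ and the field it cuts out contains $\zeta_5$. We call a local Galois representation \emph{tamely semistable} if it becomes semistable over a finite tamely ramified extension.

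\begin{theorem}\label{thm:global}
Suppose that $\rhobar$ satisfies (TW). Consider all continuous lifts $\rho:G_{F,S}\to\GL_2(\overline{\ZZ}_p)$ of $\rhobar$ which are tamely semistable at every $v\mid p$, with arbitrary Hodge--Tate weights. For each $m\ge1$, their reductions modulo $p^m\overline{\ZZ}_p$ fall into finitely many isomorphism classes.
\end{theorem}

The lifts need not be modular, and their weights need not be regular or parallel. For modular lifts we obtain an answer to Question \ref{q:main}.

\begin{corollary}\label{cor:hilbert}
Suppose that $\rhobar$ satisfies (TW). Let $\mathfrak{n}$ be a nonzero ideal of $\cO_F$ with $v^2\nmid\mathfrak{n}$ for all $v\mid p$, and let $m\ge1$. Consider the cuspidal Hilbert newforms $f$ of level dividing $\mathfrak{n}$, of any cohomological weight and any character, with $\rhobar_f\cong\rhobar$.

1. There are finitely many systems $(a_{\mathfrak{l}}(f)\bmod p^m)_{\mathfrak{l}\nmid\mathfrak{n}p}$.

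2. There is a bound $k(\rhobar,\mathfrak{n},m)$ such that each of these systems comes from such a newform whose weights are all at most $k(\rhobar,\mathfrak{n},m)$.
\end{corollary}

Both results follow from a local theorem, which holds for every residual representation. Let $\cO\subset\CC_p$ be the ring of integers of a large finite extension of $\QQ_p$, and let $(R,\fm)$ be a complete noetherian local $\cO$-algebra with the same residue field. Suppose we are given finitely many continuous representations
$$\rho_v:G_{K_v}\to\GL_2(R),$$
where each $K_v/\QQ_p$ is finite and unramified. They define a map from $\Spf R$ to the product of the rank two Emerton--Gee stacks $\mc{X}_v$ (\cite{EG23}). Let $\Spf R/J$ be the preimage of $\prod_v\mc{X}_{v,\mathrm{red}}$.

\begin{theorem}\label{thm:local}
Suppose that $R/J$ is finite. Then the points $R\to\overline{\ZZ}_p$ at which all the $\rho_v$ are tamely semistable form a relatively compact subset of $\mathrm{Hom}_{\mathrm{cont}}(R,\cO_{\CC_p})$.
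\end{theorem}

\begin{remark}
We place these points in a closed subset $\Sigma$ of the Berkovich generic fibre of $R$, defined by a convergence condition, and we show that $\Sigma$ is compact. This is not yet enough: a closed Berkovich disc is compact too. The main task is to prove that all the points of $\Sigma$ are $\CC_p$-points.

Once the Sen weights are fixed, the deformation space has expected dimension $[F:\QQ]$. For $F\ne\QQ$ it does not suffice to rule out analytic discs in $\Sigma$, because of sets like those of Wermer in complex analysis (\cite{Wer82}). Nor does our method give exact equations for $\Sigma$, since the exponents of a $p$-adic differential equation can be Liouville numbers. Instead we construct approximate equations whose precision grows much faster than their degree, and we eliminate variables.
\end{remark}

\subsection{Further directions}

We do not settle Question \ref{q:main} for all $\rhobar$ and all $p$. The hypothesis (TW) enters only through the finiteness of $R/J$, so Theorem \ref{thm:global} holds for any irreducible $\rhobar$ for which this finiteness is known. Our restriction to rank two and to unramified $p$ is more serious. Lemma \ref{lem:three} is a form of the rigidity of the hypergeometric equation, and its proof fails if there are more singular points or the rank is larger. Finally, a compact subset of $\CC_p$ can contain algebraic numbers of unbounded degree, so our results do not decide Buzzard's question.

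\subsection{Structure of the article}

We recall what we need about differential modules in \S2. In \S3 we introduce thin sets and show that a compact thin set consists of classical points. In \S4 we prove that solvability of a connection is a thin condition, and in \S5 we apply this to $(\varphi,\Gamma)$-modules. The compactness of $\Sigma$ and the main theorems are proved in \S6.

\subsection{Notation and conventions}

1. We normalize $|p|=1/p$ and put $\omega=p^{-1/(p-1)}$. The norm of a matrix is the largest norm of an entry.

2. Analytic spaces are Berkovich spaces over complete extensions of $\CC_p$. The completed residue field at $y$ is $\mc{H}(y)$. Affinoids are reduced and carry the supremum norm. The open disc of centre $c$ and radius $\delta$ is $D^-(c,\delta)$.

3. For a Laurent series $B=\sum B_jx^j$ and $h\ge0$, we put $|B|_h=\sup_j|B_j|e^{h|j|}$. This is the norm on the annulus $e^{-h}\le|x|\le e^h$, which we say has width $h$.

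\section{Brief reminders on differential modules}

\subsection{The intrinsic radius}

Let $L$ be a complete extension of $\CC_p$, let $\mc{F}$ be the completion of $L(x)$ for the Gauss norm of radius $1$, and let $\theta=x\,d/dx$. Consider a connection $\nabla=\theta+M$ with $M\in\mathrm{M}_2(\mc{F})$. Let $G_j$ be the matrix whose columns are the images of the basis vectors under
$$\binom{\nabla}{j}=\frac{x^j\partial^j}{j!},\qquad\partial=x^{-1}\nabla.$$
By the Leibniz rule, this operator has norm at most $\max_{i\le j}|G_i|$. The \emph{intrinsic radius} is
$$\IR=\min\bigl(1,\liminf_j|G_j|^{-1/j}\bigr),$$
and $\nabla$ is \emph{solvable} if $\IR=1$. Equivalently, it has a basis of horizontal sections on the generic open disc. After extending scalars, translating and rescaling, these definitions apply at any point of the line which has positive radius.

If $g$ is a map with $|g(x)/x-1|<\IR$, then the series $\sum_j(g(x)/x-1)^jG_j$ lifts $g$ to the module. We call this lift \emph{parallel transport} along $g$. It is horizontal and compatible with composition.

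\begin{theorem}\label{thm:reminders}
1. For every $j\ge1$ we have $\IR\ge\omega\,(|j!|\max_{i\le j}|G_i|)^{-1/j}$, and the right hand side tends to $\IR$.

2. (Dwork--Robba) For $j\ge1$ we have $|G_j|\le j\max(1,|M|)\,\IR^{-j}$.

3. A solvable module has a basis in which $|M|\le1$.

4. For a connection of rank two on an open annulus, $-\log\IR$ is a convex piecewise affine function of the logarithm of the radius, with slopes in $\frac12\ZZ$.
\end{theorem}

Part 1 expresses $\omega/\IR$ as the spectral radius of $\partial$ (\cite[Chapter 9]{Ked10}). Part 2 is the rank two case of \cite{DR80}. For part 3 take a cyclic basis (\cite[Theorem 6.5.3]{Ked10}), and for part 4 see \cite[Theorem 11.3.2]{Ked10}.

In a family over an affinoid, each $|G_j|$ is a continuous function on the base. Hence the condition $\IR>\lambda$ is open by part 1, and the condition $\IR=1$ is closed by part 2.

\subsection{Perturbations of constant connections}

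\begin{lemma}\label{lem:perturb}
Let $\ell$ be large in terms of $p$. Let $A\in\mathrm{M}_2(L)$ and $B\in\mathrm{M}_2(\mc{F})$ satisfy $|A|\le e^{\ell/100}$ and $|B|\le e^{-\ell}$.

1. If the eigenvalues of $A$ lie in $\ZZ_p$, then $\IR(\theta+A+B)\ge1-o(1)$, where $o(1)$ depends only on $p$ and $\ell$ and tends to $0$ as $\ell\to\infty$.

2. If $\theta+A+B$ is solvable, then each eigenvalue of $A$ is within $e^{-\ell/4}$ of $\ZZ_p$.
\end{lemma}

\begin{proof}
Put $Q=e^{\ell/100}$, and let $N$ be the largest power of $p$ below $e^{3\ell/10}$. In either part, one of the connections $\theta+A$ and $\theta+A+B$ is solvable. Call it $\nabla$, so that the other one is $\nabla'=\nabla\pm B$.

We work with power series in $s$ whose coefficients are operators, modulo $s^{N+1}$. By Theorem \ref{thm:reminders}.2, the coefficients of $Y=(1+s)^\nabla$ have norm at most $QN$. So do those of $Y^{-1}$, which is obtained by substituting $(1+s)^{-1}-1$ for $s$. If we write $(1+s)^{\nabla'}=YZ$, then
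$$(1+s)\,dZ/ds=\pm Y^{-1}BYZ.$$
Since $N(QN)^2|B|<1$, induction shows that the coefficients of $Z$ have norm at most $1$. Thus the matrices of $\nabla'$ satisfy $|G_j|\le QN$ for $j\le N$.

Part 1 now follows from Theorem \ref{thm:reminders}.1, as $|N!|=\omega^{N-1}$. In part 2 we get $|\binom{\lambda}{N}|\le QN$ for each eigenvalue $\lambda$. If the distance from $\lambda$ to $\ZZ_p$ is at least $p^{-b}$, where $p^{b+1}\le N$, then $\prod_{i<N}(\lambda-i)$ has valuation at most $N/p+\dots+N/p^b$. Hence $N/p^{b+1}\le\log_p(QN)$. This is false for large $\ell$ if $p^b$ is the least power of $p$ above $e^{\ell/4}$.
\end{proof}

\section{Thin sets}

In this section we give a criterion for a compact subset of affine space to consist of classical points. The use of resultants of increasingly accurate equations is modelled on the criteria for algebraic independence of transcendence theory (\cite{Phi86}).

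\subsection{Moderate and negligible sequences}

A sequence $(f_i)$ in a Banach algebra is \emph{moderate} if, for some $C$, we have $\|f_i\|\le\exp(C^i)$ for all large $i$. It is \emph{negligible} if, for every $C$, we have $\|f_i\|\le\exp(-C^i)$ for all large $i$. For an affinoid $U$, let $\cO^*(U)$ be the ring of moderate sequences in $\cO(U)$, modulo those which are eventually zero. For $z\in U$, let $I_z\subset\cO^*(U)$ be the ideal of sequences such that $(f_i(z))$ is negligible.

\begin{definition}
A closed subset $\Sigma$ of an analytic space is \emph{thin at} $z\in\Sigma$ if $z$ has an affinoid neighbourhood $U$ with the following property: every point of $U\setminus\Sigma$ has an affinoid neighbourhood $U'$ in $U$ such that $I_z\cO^*(U')=\cO^*(U')$. It is \emph{thin} if it is thin at each of its points.
\end{definition}

\begin{remark}\label{rem:thin}
1. Zariski closed subsets are thin. Thinness at $z$ is preserved by finite intersections, by passing to a larger closed set, and by pullback, including extension of the ground field.

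2. A thin subset of a closed analytic subspace is thin in the ambient space. Indeed, by the open mapping theorem moderate sequences lift, and a moderate sequence which vanishes on the subspace is a combination of its equations with moderate coefficients.
\end{remark}

\begin{lemma}\label{lem:runge}
Let $W$ be an affinoid and let $I\subset\cO^*(W)$ be an ideal. Suppose that $I$ generates the unit ideal locally on a Laurent domain
$$W''=\{|u_k|\le a_k,\ |g_l|\ge b_l\}.$$
Let $W'$ be obtained by strictly decreasing each $a_k$ and strictly increasing each $b_l$. Put $g=\prod_lg_l$, and fix $\epsilon>0$. Then there are $f\in I$ and integers $0\le N_i\le C^i$ such that $|f_i/g^{N_i}-1|\le\epsilon$ on $W'$ for large $i$.
\end{lemma}

\begin{proof}
Finitely many elements $f^{(1)},\dots,f^{(n)}$ of $I$ generate the unit ideal on each member of a finite affinoid cover of $W''$. Their Koszul complex is then exact on all intersections of members of the cover. The augmented \v{C}ech complex of $\cO^*$ is exact, by Tate's acyclicity theorem and the open mapping theorem. So the Koszul complex is exact on $W''$, and $\sum_\nu h^{(\nu)}f^{(\nu)}=1$ for some $h^{(\nu)}\in\cO^*(W'')$.

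Expand each $h^{(\nu)}_i$ as $\sum c_{\alpha\beta}\prod_ku_k^{\alpha_k}\prod_lg_l^{-\beta_l}$, with $c_{\alpha\beta}\in\cO(W)$ and with $\|c_{\alpha\beta}\|a^\alpha b^{-\beta}$ bounded by a fixed multiple of $\|h_i^{(\nu)}\|$. On $W'$ the terms decay geometrically. We may therefore truncate at total degree $N_i\le C^i$ while changing $\sum_\nu h_i^{(\nu)}f_i^{(\nu)}$ by at most $\epsilon$ on $W'$. After multiplication by $g^{N_i}$, the truncations form moderate sequences in $\cO(W)$.
\end{proof}

\subsection{Compact thin sets}

\begin{lemma}\label{lem:line}
Every point of a compact thin subset $\Sigma$ of $\bA^1_L$ has radius zero.
\end{lemma}

\begin{proof}
We may assume that $L$ is algebraically closed. The radius is upper semicontinuous, so it attains its maximum $r$ on $\Sigma$ at some point $z$. Suppose that $r>0$, and for $\varrho\ge r$ let $z_\varrho$ be the point of radius $\varrho$ above $z$. Let $U$ be as in the definition of thinness.

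For some $r'>r$, the function $\log|f(z_\varrho)|$ is convex in $\log\varrho$ on $[r,r']$ for all $f\in\cO(U)$. Hence a moderate sequence which is negligible at $z$ is negligible at $z_\varrho$ for $r<\varrho<r'$. So $I_z$ does not generate the unit ideal near $z_\varrho$. But $z_\varrho\notin\Sigma$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:classical}
A compact thin subset $\Sigma$ of $\bA^n_{\CC_p}$ is a compact subset of $\CC_p^n$.
\end{proposition}

\begin{proof}
Let $\pi:\bA^n\to\bA^{n-1}$ forget a coordinate $T$. We show that $\pi(\Sigma)$ is thin. By induction and Lemma \ref{lem:line}, each coordinate then takes values in $\CC_p$ on $\Sigma$. This suffices, since the Berkovich topology induces the usual topology on $\CC_p^n$.

Let $z\in\Sigma$ and $x=\pi(z)$. By Lemma \ref{lem:line}, the geometric fibre of $\Sigma$ over $x$ is a compact set of classical points. The nonzero absolute values of a polynomial on such a set are discrete. Take $P\in\mc{H}(x)[T]$ to be the minimal polynomial of an algebraic point very close to $z$. We can then find $|P(z)|<a<b$ such that, in the fibre, $\{|P|\le b\}$ lies in the interior of the neighbourhood $U$ of $z$, and $\{a\le|P|\le b\}$ misses $\Sigma$. After approximating the coefficients of $P$, both properties hold over an affinoid neighbourhood $V$ of $x$. Put
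$$W=\{|P|\le b\}\subset V\times\bA^1.$$

Apply Lemma \ref{lem:runge} to $I_z$, with $W''=\{|P|\ge a\}$ and $W'=\{|P|=b\}$. We obtain $f^0\in I_z$ with $|f^0_i-P^{N_i}|\le\epsilon b^{N_i}$ on $W'$, and hence on $W$. If $\epsilon$ is small, Weierstrass division shows that $\cO(W)/f_i^0$ is free over $\cO(V)$ of rank $d_i=N_i\deg P$. On the geometric fibre over $x$, the absolute value of $f_i^0$ equals that of the monic polynomial with the same zeros. So one of these zeros, say $z_i$, is within $|f_i^0(z)|^{1/d_i}$ of a fixed lift of $z$. As $d_i$ grows at most exponentially, these distances are negligible.

Now let $y\in V\setminus\pi(\Sigma)$. Apply Lemma \ref{lem:runge} to the preimage of a Laurent neighbourhood of $y$ which misses $\pi(\Sigma)$. This gives $f\in I_z$ which has a moderate inverse over a smaller neighbourhood $V'$ of $y$. Let $h_i\in\cO(V)$ be the norm of $f_i$ from $\cO(W)/f_i^0$. Its value at any point is a product of $d_i$ values of $f_i$. So $h$ is moderate on $V$ and has a moderate inverse on $V'$. Cauchy's estimate on a fixed disc around $z$ shows that $(f_i(z_i))$ is negligible, and therefore $h\in I_x$. Thus $\pi(\Sigma)$ is thin at $x$.
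\end{proof}

\section{Solvability in families}

In this section $U$ is an affinoid over $\CC_p$, and $\theta+M$ is a family of connections of rank two on an annulus of width $h>0$, parametrized by $U$. We prove the following statement.

\begin{theorem}\label{thm:thin}
Suppose that the fibre at $z\in U$ is solvable at every radius. Then the set of $y\in U$ whose fibre is solvable at radius $1$ is thin at $z$.
\end{theorem}

\subsection{Almost constant bases}

The next lemma uses the averaging construction from Dwork's approach (\cite{Dwo97}, \cite[Chapter 13]{Ked10}) to the exponents of Christol and Mebkhout.

\begin{lemma}\label{lem:almost}
There are arbitrarily large $\ell$ with the following property. After shrinking $U$ around $z$ and changing the basis on the annulus of width $h/8$, we have $M=A+B$, where $A$ does not depend on $x$, the series $B$ has no constant term, and
$$|A|\le e^{\ell/100},\qquad|B|_{h/8}\le e^{-\ell}.$$
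\end{lemma}

\begin{proof}
It is enough to obtain strict inequalities over $\mc{H}(z)$, since a change of basis can be approximated over a neighbourhood of $z$. Parallel transport along $x\mapsto\zeta x$ gives a horizontal action of $\mu_{p^m}$. By Theorem \ref{thm:reminders}.2, its matrices have norm $e^{O(m)}$.

Decompose the two basis vectors into eigenvectors for this action, again of norm $e^{O(m)}$. For some pair $s_1,s_2$ of these eigenvectors, the determinant $\Delta$ has norm at least $1$ at radius $1$. By the theory of Newton polygons, $\Delta$ has $O(m)$ zeros on the annulus of width $h/2$. Its zeros are permuted freely by $\mu_{p^m}$, so for large $m$ there are none. Then $\log|\Delta|$ is affine there, and $|\Delta^{-1}|_{h/2}\le e^{O(m)}$.

In the basis $s_1,s_2$ we thus have $|M|_{h/2}\le e^{O(m)}$. Replace $s_1$ by $x^js_1$, where $|j|<p^m/2$ is chosen so that both vectors have the same character. The new matrix is a series in $x^{p^m}$. For $k\ne0$, the coefficient of $x^{kp^m}$ in an entry was previously the coefficient of $x^{kp^m}$ or of $x^{kp^m\pm j}$. It is therefore bounded by $\exp(O(m)-h|k|p^m/4)$. We may take $\ell=hp^m/10$.
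\end{proof}

\subsection{The iteration}

Fix a large $\ell_0$ and a basis as in Lemma \ref{lem:almost}. We add a parameter $w$ and consider
$$\nabla_w=\theta+A+\begin{pmatrix}w&0\\0&-w\end{pmatrix}+B.$$
We shall make the nonconstant part of $\nabla_w$ smaller and smaller. The scheme is a $p$-adic version of Eliasson's almost reducibility (\cite{Eli92}), with the nonresonant terms removed as in \cite{HY12}. For us it is essential that each resonance only doubles a degree.

Write $q(A)=(\tr A)^2-4\det A$, and put
$$\ell_{i+1}=\ell_i^2,\qquad h_i=\ell_i^{-4},\qquad\delta_i=e^{-\ell_i/5}.$$

\begin{proposition}\label{prop:kam}
There are $\sigma_i\in\ZZ_p$, decreasing open neighbourhoods $V_i$ of $(z,0)$ in $U\times\bA^1$, and bases over $V_i$ on the annulus of width $h_i$ in which $\nabla_w=\theta+A_i+B_i$, with the following properties.

1. The matrix $A_i$ does not depend on $x$, the series $B_i$ has no constant term, and $\tr A_i-\tr A\in\ZZ$. Moreover $|A_i|\le e^{\ell_i/100}$ and $|B_i|_{h_i}\le e^{-\ell_i}$.

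2. With $q_i=q(A_i)$, the map $(y,q_i):V_i\to U\times D^-(\sigma_i^2,\delta_i)$ is finite and flat, of degree $d_i\le2^{i+1}$.

3. We have $|q_i(z,0)-\sigma_i^2|\le e^{-\ell_i/4}$, and $|w|\le e^{\ell_0/100}$ on $V_i$.
\end{proposition}

\begin{proof}
For $i=0$ we keep the given basis. Lemma \ref{lem:perturb}.2 provides $\sigma_0$, and we set $V_0=\{|q_0-\sigma_0^2|<\delta_0\}$. The assertions hold because $q_0$ is quadratic in $w$ with leading coefficient $4$.

Suppose that step $i$ is complete, and write $\ell=\ell_i$. We first arrange that $\nabla_w=\theta+A'+B'$ over $V_i$, where
\begin{equation}\label{eq:nonres}
|A'|\le e^{\ell/100},\quad|B'|_{h'}\le e^{-9\ell/10},\quad|q(A')-j^2|\ge\delta_i\ \text{ for }1\le j\le N,
\end{equation}
and $(h',N)$ is either $(\ell^{-4},\ell^7)$ or $(\ell^{-7},\ell^{10})$.

If $|\sigma_i^2-j^2|\ge\delta_i$ for all integers $1\le j\le\ell^7$, then \eqref{eq:nonres} already holds with the first choice. Otherwise, fix $j$ for which this fails. As $\delta_i<\ell^{-14}\le|j|^2$, the function $q_i$ has an analytic square root $\lambda$ with $|\lambda-j|<\delta_i/|j|$. Let $\Pi$ be the projector of $A_i$ for the eigenvalue $(\tr A_i+\lambda)/2$. It satisfies $|j\Pi|\le e^{\ell/100}$. Change the basis by $x^{-j}\Pi+1-\Pi$. On the annulus of width $\ell^{-7}$, this matrix and its inverse have norm at most $\ell^7e^{1+\ell/100}$. We get
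$$A'=A_i-j\Pi,\qquad q(A')=(\lambda-j)^2.$$
Since $|q(A')|\le\ell^{14}\delta_i^2<\ell^{-20}$, the estimates \eqref{eq:nonres} hold with the second choice.

In both cases, $(y,q(A'))$ is finite flat of degree at most $2d_i$ over the product of $U$ with an open disc $D'$ of radius at least $e^{-2\ell/5}$.

Next we remove the terms in $x^{\pm1},\dots,x^{\pm N}$. The operator $a=\mathrm{ad}\,A'$ satisfies $a^3=q(A')a$, so
$$(j+a)^{-1}=\frac{j^2-q(A')-ja+a^2}{j\,(j^2-q(A'))}$$
has norm at most $e^{\ell/4}$ for these exponents $j$. Given a Laurent series $Z$ of matrices, there is thus a unique way to write
$$Z=B''-(\theta Y+[A',Y]),$$
where $Y$ involves only these exponents and $B''$ involves none of them. We have $|Y|_{h'}\le e^{\ell/4}|Z|_{h'}$ and $|B''|_{h'}\le|Z|_{h'}$. The change of basis $1+Y$ transforms $\theta+A'+B'$ into $\theta+A'+B''$ exactly when
$$Z=B'+B'Y-YB''.$$
The right hand side is a contraction of the ball $|Z|_{h'}\le e^{-9\ell/10}$, where the coefficients are bounded analytic functions on $V_i$. So there is a solution.

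Let $A_{i+1}$ be the constant term of $A'+B''$, and let $B_{i+1}$ be the rest. Since $h_{i+1}\le h'/2$, we have
$$|B_{i+1}|_{h_{i+1}}\le e^{-Nh'/2}=e^{-\ell^3/2}\le e^{-\ell_{i+1}}.$$
A change of basis $g$ adds $\theta(\det g)/\det g$ to the trace, and for our matrices $g$ its constant term is an integer. This proves part 1.

Finally, $|q_{i+1}-q(A')|\le e^{-4\ell/5}$, which is less than the radius of $D'$. So the two functions define the same preimages of all sufficiently large closed subdiscs of $D'$. By Rouch\'e's theorem on the fibres, $(y,q_{i+1}):V_i\to U\times D'$ is again finite flat of the same degree. Lemma \ref{lem:perturb}.2 at $(z,0)$ provides $\sigma_{i+1}$. The disc $D^-(\sigma_{i+1}^2,\delta_{i+1})$ contains $q_{i+1}(z,0)$, so it lies in $D'$, and we let $V_{i+1}$ be its preimage.
\end{proof}

\subsection{Approximate equations}

\begin{proof}[Proof of Theorem \ref{thm:thin}]
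Put $Q=e^{\ell_0/100}$. The norm of $w$ along the map of Proposition \ref{prop:kam}.2 is an analytic function on $U\times D^-(\sigma_i^2,\delta_i)$. It is bounded by $Q^{d_i}$ and vanishes at $(z,q_i(z,0))$. Let $f_i\in\cO(U)$ be its restriction to the centre $\sigma_i^2$. Then $(f_i)$ is moderate. The Schwarz lemma gives
$$|f_i(z)|\le Q^{d_i}e^{-\ell_i/20},$$
which is negligible because $\ell_i=\ell_0^{2^i}$.

Lemma \ref{lem:perturb}.2, applied to every $A_i$, shows that $\tr A(z)\in\ZZ_p$. By Remark \ref{rem:thin}, we may replace $U$ by the closed subspace on which $\tr A=\tr A(z)$. At a point of $V_i$ where $q_i=\sigma_i^2$, the eigenvalues of $A_i$ then lie in $\ZZ_p$. So $\IR(\nabla_w)\ge1-o(1)$ at all such points, uniformly as $i\to\infty$.

Suppose that the fibre at $y$ is not solvable. In the basis of Lemma \ref{lem:almost}, we have $|G_j(y)|>2jQ$ for some $j$. This inequality persists for $\nabla_w$ on $U'\times\{|w|\le\eta\}$, for some affinoid neighbourhood $U'$ of $y$ and some $\eta>0$. By Theorem \ref{thm:reminders}.2, for large $i$ this set contains no point of $V_i$ with $q_i=\sigma_i^2$. Hence $|f_i|\ge\eta^{d_i}$ on $U'$, and $f$ is a unit of $\cO^*(U')$.
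\end{proof}

\section{Solvable $(\varphi,\Gamma)$-modules}

\subsection{Equivariant bundles on annuli}

Let $\Gamma=\ZZ_p^\times$ and $\Gamma_1=1+p\ZZ_p$. On the open unit disc we have the maps $\gamma_a(X)=(1+X)^a-1$ for $a\in\Gamma$, and $\varphi(X)=(1+X)^p-1$. The group $\mu_p$ acts by multiplying $1+X$. The function
$$u=\prod_{a\in\mu_{p-1}}\gamma_a(X)\in X^{p-1}\ZZ_p[[X]]^\times$$
is a coordinate on the quotient of the disc by $\mu_{p-1}\subset\Gamma$.

Fix $r_0\in p^{\QQ}$ with $\omega^p<r_0<\omega$. Put $r_n=r_0^{1/p^n}$, and let $\xi_n$ be the Gauss point of radius $r_n$. Set
$$Y_n=\{r_n\le|X|<1\},\qquad P_n=\{r_n\le|X|\le r_{n+1}\}.$$
We call $\xi_n$ and $\xi_{n+1}$ the \emph{ends} of $P_n$. For $n\ge1$, the map $\varphi:P_n\to P_{n-1}$ is a $\mu_p$-torsor. The zeros of $t=\log(1+X)$ in $P_n$ are the points where $1+X$ has order $p^{n+1}$. We call them the \emph{singular points}. Let $\mc{T}_n$ be the tree spanned by the ends and the singular points, with the singular points themselves removed.

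A \emph{$\Gamma$-bundle} is a vector bundle of rank two with a continuous semilinear action of $\Gamma$. The infinitesimal action lifts the vector field $t(1+X)\,d/dX$ (\cite{Ber02}). It defines a connection with logarithmic poles at the singular points. Exponentiating, we see that some open subgroup of $\Gamma$ acts by parallel transport at the ends.

\begin{definition}
A $\Gamma$-bundle on $P_n$ over a complete field is \emph{$\Gamma$-solvable} if $\IR=1$ at every point of $\mc{T}_n$, and all of $\Gamma_1$ acts by parallel transport at the ends.
\end{definition}

This property is preserved by pullback along $\varphi$. By Theorem \ref{thm:reminders}.2 it is closed in families, since the series defining parallel transport converges uniformly on the locus where $\IR=1$. It also implies that the residues have eigenvalues in $\ZZ_p$: apply Lemma \ref{lem:perturb}.2 on circles which shrink to a singular point.

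\subsection{Frobenius descent}

We need a version of the Frobenius antecedent (\cite[Chapter 10]{Ked10}) which allows singular points and parameters.

\begin{lemma}\label{lem:descent}
Let $n\ge1$, and let $E$ be a $\Gamma$-bundle on $U\times P_n$ whose fibre at $z$ is $\Gamma$-solvable. After shrinking $U$ around $z$, the following statements hold.

1. The group $\Gamma_1$ acts by parallel transport at the ends, in every fibre.

2. There is an action of $\mu_p$ on $E$ which is parallel transport at the ends. It descends $E$ to a $\Gamma$-bundle $E'$ on $U\times P_{n-1}$, and $E'_z$ is $\Gamma$-solvable.

3. If $E_y$ is solvable at the ends, then so is $E'_y$.
\end{lemma}

\begin{proof}
Choose $\varrho\in p^{\QQ}$ with $\omega<\varrho<\omega^{1/p}$. The closed discs of radius $\varrho$ around the singular points each contain one $\mu_p$-orbit of singular points. Let $\Omega$ be the complement in $P_n$ of the corresponding open discs. It is a connected affinoid, and its Shilov boundary is a finite subset of $\mc{T}_n$. By shrinking $U$, we can make $\IR$ as close to $1$ as we like on this finite set. By the maximum principle, parallel transport then converges on $U\times\Omega$ along $\mu_p$ and along $\gamma_a$ for $a\equiv1\bmod p^n$. At the ends it converges along all of $\Gamma_1$.

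At an end, the given action of $\Gamma_1$ commutes with parallel transport. Their ratio is thus a homomorphism from $\Gamma_1$ to the linear automorphisms. It has finite image in each fibre and is trivial at $z$. Near $z$, the image of a generator is at distance less than $\omega$ from $1$, so it equals $1$. This proves part 1. For $a\equiv1\bmod p^n$ the ratio is a horizontal automorphism over $\Omega$, so $\gamma_a$ acts by parallel transport on all of $\Omega$.

Let $\zeta\in\mu_p$, and let $\Delta$ be one of the closed discs. Choose $a\equiv1\bmod p^n$ such that $\gamma_a$ agrees with $\zeta$ on the singular points of $\Delta$. The map $g=\gamma_a^{-1}\zeta$ preserves $\Delta$ and fixes these points. The matrix of $(d/dX)^j$ has poles of order at most $j$, so each term of the series for parallel transport along $g$ is holomorphic on $\Delta$. The series converges at the boundary point, hence on $\Delta$. Composing with $\gamma_a$, we extend the action of $\zeta$ from $\Omega$ over $\Delta$. The group law and the compatibility with $\Gamma$ can be checked on $\Omega$, and \'etale descent gives $E'$.

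For $\xi\in\mc{T}_n$, the generic disc at $\xi$ maps onto the generic disc at $\varphi(\xi)$. This map is an isomorphism if the radius of $\xi$ is at most $\omega$, and a $\mu_p$-torsor otherwise. In the second case, horizontal sections descend provided that $\mu_p$ acts by parallel transport at $\xi$. This holds at the ends, which proves part 3. For the fibre at $z$ it holds at every such $\xi$, since for this fibre we may take $\varrho$ arbitrarily close to $\omega$. So $E'_z$ is $\Gamma$-solvable.
\end{proof}

\subsection{A maximum principle}

\begin{lemma}\label{lem:three}
Let $E$ be a $\Gamma$-bundle on $P_0$ over a complete field. Suppose that $E$ is solvable at both ends and that its residues have eigenvalues in $\ZZ_p$. Then $\IR=1$ on $\mc{T}_0$.
\end{lemma}

\begin{proof}
The quotient map by $\mu_{p-1}$ is an isomorphism on each open disc of $P_0$, so it preserves $\IR$. On the quotient there is a single singular point, and we rescale $u$ to put it at $u=1$. The tree now has three branches, which leave the Gauss point $\xi$ in the directions of $0$, $1$ and $\infty$.

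Put $g=-\log\IR\ge0$. On each branch, with $\xi$ included, $g$ is convex, being the maximum of $0$ and an upper limit of convex functions. It vanishes at the two ends. It tends to $0$ along the branch towards $1$, by Lemma \ref{lem:perturb}.1. So it is enough to prove that $g(\xi)=0$.

Suppose that $g(\xi)>0$. Let $\eta_0,\eta_1,\eta_\infty$ be the points of the three branches at a small logarithmic distance $\delta$ from $\xi$. Wherever $g$ is positive, its slope away from $\xi$ is negative, and hence at most $-1/2$ by Theorem \ref{thm:reminders}.4. Therefore
$$g(\eta_0)+g(\eta_1)+g(\eta_\infty)\le3g(\xi)-3\delta/2.$$

On the other hand, choose a basis on the quotient annulus and let $H_j$ be the matrix of $(d/du)^j/j!$. Then $(u(u-1))^jH_j$ is holomorphic. For a nonzero holomorphic function $f$, the three slopes of $\log|f|$ at $\xi$ have nonnegative sum, and $\log|f|$ is convex on each branch. It follows that
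$$\phi=\limsup_j\frac1j\log|(u(u-1))^jH_j|$$
satisfies $3\phi(\xi)\le\phi(\eta_0)+\phi(\eta_1)+\phi(\eta_\infty)$. By the definition of $\IR$, we have $\phi(\xi)=g(\xi)$, while $\phi\le g$ at $\eta_0$ and $\eta_1$, and $\phi\le g+\delta$ at $\eta_\infty$. Hence
$$g(\eta_0)+g(\eta_1)+g(\eta_\infty)\ge3g(\xi)-\delta,$$
a contradiction.
\end{proof}

\subsection{The solvable locus}

Let $R$ and the $\rho_v$ be as in \S\ref{subsec:main}. Let $\fX$ be the reduced generic fibre of $\Spf R$ over $\CC_p$. It is a closed subspace of an open polydisc. Over an affinoid $U\subset\fX$, and for $n$ large, the construction of Berger and Colmez (\cite{BC08}) attaches a $(\varphi,\Gamma)$-module to each $\rho_v$. Since $K_v$ is unramified, it consists of one $\Gamma$-bundle on $U\times Y_n$ for each embedding of $K_v$, and $\varphi$ permutes the embeddings.

We write $D$ for the collection of all these bundles and suppress the indices. Thus $\varphi^*D\cong D$ over $Y_{n+1}$, and a condition on $D$ is imposed on every member of the collection.

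\begin{definition}
Let $\Sigma$ be the set of $y\in\fX$ such that $D_y$ is $\Gamma$-solvable on $P_n$ for all large $n$.
\end{definition}

\begin{proposition}\label{prop:sigma}
1. The set $\Sigma$ contains the tamely semistable points.

2. If $y\in\Sigma$, then $D_y$ extends uniquely to a $(\varphi,\Gamma)$-module on $Y_0$, and the extension is $\Gamma$-solvable on every $P_n$.

3. The set $\Sigma$ is closed and thin.
\end{proposition}

\begin{proof}
1. Choose a tame extension over which the representation is semistable. After enlarging it, its Robba ring is obtained by an unramified extension of scalars and by adjoining $X^{1/e}$, with $p\nmid e$. By Berger's comparison theorem (\cite[\S3]{Ber02}), $D_y$ has a $\Gamma_1$-invariant basis once we also adjoin $\log X$ and $1/t$. The functions $X^{1/e}$, $\log X$ and $1/t$ have analytic branches on every open disc of $Y_n$ which avoids the singular points. So $\IR=1$ on $\mc{T}_n$ for large $n$. The action of $\Gamma_1$ on these functions is given by
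$$\gamma(X^{1/e})=X^{1/e}(\gamma(X)/X)^{1/e},\qquad\gamma(\log X)=\log X+\log(\gamma(X)/X),$$
and this agrees with its action on their branches. So $\Gamma_1$ acts by parallel transport.

2. Suppose that $D_y$ is defined on $Y_n$, with $n\ge1$, and is $\Gamma$-solvable on $P_n$. Lemma \ref{lem:descent} gives an action of $\mu_p$ over $P_n$. The isomorphism $\varphi^*D_y\cong D_y$ gives one over $Y_{n+1}$. Both are parallel transport at $\xi_{n+1}$, so they glue. Descent extends $D_y$ to $Y_{n-1}$, and we repeat. The extension is unique because an action over $Y_n$ is determined by its restriction to $Y_{n+1}$.

3. Choose $n$ so that $D$ is defined on $U\times Y_{n-1}$. By part 2, a point $y\in U$ lies in $\Sigma$ if and only if $D_y$ is $\Gamma$-solvable on $P_n$. So $\Sigma$ is closed.

Let $z\in\Sigma$, and take $U$ to be a neighbourhood of $z$. After shrinking $U$, we can apply Lemma \ref{lem:descent} $n$ times and descend $D$ from $U\times P_n$ to $U\times P_0$. This does not change the residues, as $\varphi$ is \'etale. Let $\Sigma'$ be the set of $y\in U$ such that $D_y$ is solvable at both ends of $P_n$, and its residues have the same characteristic polynomials as those of $D_z$. These polynomials have their roots in $\ZZ_p$, so the last condition is Zariski closed. By Theorem \ref{thm:thin} and Remark \ref{rem:thin}, $\Sigma'$ is thin at $z$. By Lemmas \ref{lem:descent} and \ref{lem:three}, we have $\Sigma'\subset\Sigma$. Hence $\Sigma$ is thin at $z$.
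\end{proof}

\section{Compactness results}

It remains to keep $\Sigma$ away from the boundary of $\fX$. Near the boundary, the general theory gives no uniform control on the matrices of $\varphi$ and $\Gamma$. We obtain such control from solvability. In this section $L$ is a complete algebraically closed extension of $\CC_p$.

\subsection{Normalized traces}

Let $\mc{F}_n$ be the completed residue field of $\xi_n$ over $L$, with coordinate $X_n$. We regard $\mc{F}_0\subset\mc{F}_1\subset\cdots$ as a tower by means of $\varphi$. For $n\ge s$, let $T_s:\mc{F}_n\to\mc{F}_s$ be the normalized trace. The elements $X_n^i$ with $0\le i<p^{n-s}$ form an orthogonal basis over $\mc{F}_s$, and $T_s(X_n^i)=(-1)^i$. So $\|T_s\|\le r_0^{-1}$.

We recall the basic estimate of the method of Tate and Sen (compare \cite{CC98,BC08}). For $s\ge1$ and $\gamma=\gamma_{1+p^s}$,
\begin{equation}\label{eq:tate}
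|(\gamma-1)f|\ge r_0^2|f|\qquad\text{if }T_sf=0.
\end{equation}
Indeed, the kernel is the direct sum of the $\gamma$-stable subspaces $(1+X_l)^i\mc{F}_{l-1}$, for $s<l\le n$ and $0<i<p$. The projections onto them have norm at most $r_0^{-1}$. On such a subspace $\gamma$ acts by $f\mapsto(1+X_{l-s})^i\gamma(f)$. Here $|(1+X_{l-s})^i-1|=r_{l-s}\ge r_0$, while the norm of $\gamma-1$ on $\mc{F}_{l-1}$ is at most $r_{l-s-1}/r_{l-1}<r_{l-s}$.

\begin{lemma}\label{lem:norms}
There are constants $s$ and $C$, depending only on $p$ and $r_0$, with the following property. Let $E$ be a solvable differential module of rank two over $\mc{F}_0$, on which $\Gamma_1$ acts by parallel transport. Let $n\ge s$, and let $\|\cdot\|$ be any $\Gamma_1$-invariant norm on the $\mc{F}_n$-vector space $E\otimes\mc{F}_n$.

1. We have $\|T_sv\|\le C\|v\|$ for all $v$.

2. The operator norm of $\gamma_a-1$ on $E\otimes\mc{F}_s$ tends to $0$ as $a\to1$, at a rate which depends only on $p$ and $r_0$.
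\end{lemma}

\begin{proof}
Choose a basis $e_1,e_2$ as in Theorem \ref{thm:reminders}.3, with supremum norm $|\cdot|$. For a suitable uniform $s$, the matrix of $\gamma=\gamma_{1+p^s}$ is $1+(g_{ij})$ with $|g_{ij}|\le r_0^5$.

1. Choose $v$ with $|v|=1$ and $\|v\|\le2\inf_{|v'|=1}\|v'\|$. After permuting the basis and scaling, we may assume that $v=e_1+xe_2$ with $|x|\le1$, and that $\|e_2\|=1$. Put $\varrho=\|v\|\le2$. The choice of $v$ implies
$$\tfrac12\max(\varrho|\alpha|,|\beta|)\le\|\alpha v+\beta e_2\|\le\max(\varrho|\alpha|,|\beta|).$$
As $\|\gamma v\|=\varrho$, the coefficient of $e_2$ in $\gamma v$, for the basis $v,e_2$, has absolute value at most $2\varrho$. This coefficient is $\gamma(x)-x+b(x)$, where
$$b(x)=g_{21}+g_{22}\gamma(x)-g_{11}x-g_{12}x\gamma(x).$$
Put $x_0=T_sx$. Then $b(x_0)\in\mc{F}_s$ and $|b(x)-b(x_0)|\le r_0^4|x-x_0|$. Applying $1-T_s$ and using \eqref{eq:tate}, we get
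$$r_0^2|x-x_0|\le r_0^{-1}\max(2\varrho,\,r_0^4|x-x_0|).$$
So $|x-x_0|\le2r_0^{-3}\varrho$. With $v_0=e_1+x_0e_2$, the norm of $\alpha v_0+\beta e_2$ is therefore uniformly comparable to $\max(\varrho|\alpha|,|\beta|)$. The basis $v_0,e_2$ is defined over $\mc{F}_s$, and part 1 follows.

2. Since $|x_0|\le r_0^{-1}$, there is a uniform power $\gamma'=\gamma^{p^k}$ such that $\gamma'-1$ has norm at most $|p|$ on $\mc{F}_s$, and on $E\otimes\mc{F}_s$ for the supremum norm of $v_0,e_2$. By invariance, the coefficient of $e_2$ in $\gamma'v_0$ is also at most $C'\varrho$, with $C'$ uniform. Put $\varrho'=\min(1,pC'\varrho)$. For the norm $\max(\varrho'|\alpha|,|\beta|)$, the operator $\gamma'-1$ still has norm at most $|p|$. Hence $\gamma'^{p^j}-1$ has norm at most $|p|^{j+1}$. This norm is uniformly comparable to $\|\cdot\|$.
\end{proof}

\subsection{Bounded heights}

Let $\bA_L$ be the $p$-adic completion of $\cO_L((X))$, and let $\bA_L^\dagger$ be the subring of series which converge on some $Y_n$. An $L$-valued point $y$ of $\fX$ gives an \'etale $(\varphi,\Gamma)$-module $\bD_y$ over $\bA_L$. We use the overconvergence theorem in its integral form (\cite{BC08}, \cite{Por22}), applied to a formal model of an affinoid containing $y$. It says that $\bD_y$ descends to a free \'etale $(\varphi,\Gamma)$-module $\bD_y^\dagger$ over $\bA_L^\dagger$, which gives $D_y$ by extension of scalars.

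\begin{proposition}\label{prop:height}
There are integers $h$ and $k$, depending only on $p$ and the residual representations, with the following property. If $y$ lies over $\Sigma$, then $\bD_y/p$ has a $\mu_{p-1}$-invariant basis such that:

1. The matrix of $\varphi$ and its inverse have entries in $X^{-h}(\cO_L/p)[[X]]$.

2. The matrix of $\gamma_{1+p}^{p^k}$ lies in $1+X\mathrm{M}_2((\cO_L/p)[[X]])$.
\end{proposition}

\begin{proof}
We write $C$ for constants which do not depend on $y$. Fix a $\mu_{p-1}$-invariant basis $\bar e$ of the residual $(\varphi,\Gamma)$-module, and lift it to an invariant basis $e$ of $\bD_y^\dagger$. For $r$ close to $1$, write $|\cdot|_{e,r}$ for the supremum norm of this basis at radius $r$. The matrices of $\varphi$ and of a given $\gamma\in\Gamma$, and their inverses, are integral and overconvergent. So they are bounded by $r^{-c}$ for some $c$, which may depend on $y$. It follows that
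$$\|v\|_r=\lim_{j\to\infty}|\varphi^jv|_{e,\,r^{1/p^j}}$$
exists and is a $\Gamma$-invariant norm, with $\|\varphi v\|_{r^{1/p}}=\|v\|_r$. By Proposition \ref{prop:sigma}.2, it is defined for all $r\ge r_0$. Its ratio to $|\cdot|_{e,r}$ tends to $1$ as $r\to1$. We define a norm on $\wedge^2D_y$ in the same way.

Let $\overline{\Phi}_n$ be the matrix of $\varphi^n$ on $\bar e$. The pole orders of $\overline{\Phi}_n^{\pm1}$ are at most $Cp^n$. Lift $\overline{\Phi}_n$ to a $\mu_{p-1}$-invariant matrix $M_n$ with entries in $X^{-Cp^n}\cO[[X]]$. Let $\psi$ be the usual left inverse of $\varphi$, and put
$$(v_1,v_2)=\psi^n(eM_n),$$
where $n$ is large in terms of $y$. This pair reduces to $\bar e$, so it is an invariant basis of $\bD_y^\dagger$. Let $s$ be as in Lemma \ref{lem:norms}. The operator $\varphi^n\psi^n$ is the normalized trace from $Y_{n+s}$ to $Y_s$, so the $v_i$ extend to $Y_s$. The vectors $eM_n$ have norm at most $C$ at radius $r_{n+s}$. Lemma \ref{lem:norms}.1 gives $\|v_i\|_{r_s}\le C$. By integrality and the convexity of Gauss norms, it follows that
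\begin{equation}\label{eq:upper}
\|v_i\|_r\le C\qquad\text{for }r_s\le r<1.
\end{equation}

The section $v_1\wedge v_2$ has finitely many zeros in $Y_s$. If it vanishes where $u=\alpha$, then after a permutation $v_1+cv_2$ vanishes there, for some $c\in\cO_L$. Replace $v_1$ by $(v_1+cv_2)/(1-\alpha/u)$. The denominator is a unit of $\bA_L^\dagger$, it reduces to $1$, and its Gauss norms are at least $1$. So we still have an invariant basis satisfying \eqref{eq:upper}. After finitely many steps, $v_1\wedge v_2$ has no zeros in $Y_s$.

For large $j$, we then have $\varphi^j(v_1\wedge v_2)=f_j\,e_1\wedge e_2$, where $f_j$ has no zeros in $Y_{s+j}$ and reduces to $\pm\det\overline{\Phi}_j$. The Gauss norm of $f_j$ at radius $r$ is thus $r^{o_j}$, where $o_j\le Cp^j$ is the order of this reduction. Hence
$$\|v_1\wedge v_2\|_r\ge r^C\qquad\text{for }r_s\le r<1.$$
Together with \eqref{eq:upper}, this shows that $\|\cdot\|_r$ is uniformly comparable to the supremum norm of $v_1,v_2$ for $r\ge r_s$.

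In this basis, the matrix of $\varphi$ and its inverse are therefore bounded by $C$ at radius $r_{s+1}$. Their coefficients of $X^{-i}$ are bounded by $Cr_{s+1}^i$, which gives part 1. By Lemma \ref{lem:norms}.2, for a uniform $k$ the matrix of $\gamma_{1+p}^{p^k}$ is within $|p|$ of $1$ at radius $r_s$. The coefficients of $X^i$ with $i\le0$ in the difference are then divisible by $p$, which gives part 2.
\end{proof}

\subsection{Proofs of the main theorems}

We use two facts from \cite{EG23}. First, $\mc{X}_v$ is a noetherian formal algebraic stack, and $\mc{X}_{v,\mathrm{red}}$ is of finite type over $\FF_p$. Second, the weak Wach modules of bounded height and bounded level form, modulo $p$, an algebraic stack of finite type which maps to $\mc{X}_v$ (\cite[\S3.3]{EG23}). These are the $\varphi$-stable lattices $\mathfrak{M}$, over power series in $u$, such that a fixed power of $u$ kills the cokernel of Frobenius and a fixed open subgroup of $\Gamma_1$ acts trivially on $\mathfrak{M}/u$.

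\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $y$ be an $L$-valued point over $\Sigma$. Multiply the basis of Proposition \ref{prop:height} by a fixed power of $u$. It then spans a weak Wach module over $\cO_L/p$, whose height and level are bounded independently of $y$. So the map $\Spec\cO_L/p\to\prod_v\mc{X}_v$ factors through a fixed algebraic stack of finite type. On that stack, the preimage of $\prod_v\mc{X}_{v,\mathrm{red}}$ is cut out by a nilpotent ideal. Hence $y(J^N)\subset p\cO_L$ for some $N$ independent of $y$.

As $R/J$ is finite, the ideal $J$ contains a power of $\fm$. So $\Sigma$ lies in an affinoid of $\fX$. By Proposition \ref{prop:sigma} and Remark \ref{rem:thin}, it is a compact thin subset of an affine space, and it contains the tamely semistable points. We conclude by Proposition \ref{prop:classical}.
\end{proof}

For the global statements we need the following results. The second goes back to Snowden and Kisin.

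\begin{theorem}[{\cite[Propositions 3.1.2 and 4.1.2]{EGPZ26}}]\label{thm:egpz}
Let $\varepsilon$ be the cyclotomic character, and let $\chi$ be the product of $\varepsilon^{-1}$ with the Teichm\"uller lift of $\overline{\varepsilon}\det\rhobar$. For each $v\mid p$ there is a finite tame extension $F_v'/F_v$ such that:

1. The reduced substack of the Emerton--Gee stack of determinant $\chi$ lies in the special fibre of the substack of representations which have Hodge--Tate weights $\{0,1\}$ and are semistable over $F_v'$.

2. If $\rhobar$ satisfies (TW), the deformation ring of $\rhobar$ with determinant $\chi$, with these conditions at $v\mid p$ and no condition at the other places of $S$, is finite over $\cO$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Let $R$ be the universal deformation ring of $\rhobar$, and let the $\rho_v$ be the restrictions of the universal deformation at the places $v\mid p$. We check that $R/J$ is finite. It suffices to treat each quotient $R'$ of $R/J$ which is a domain.

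In rank one, the reduced Emerton--Gee stack parametrizes the unramified twists of finitely many characters (\cite[\S7.2]{EG23}). So the ratio of the determinant over $R'$ to $\det\rhobar$ is unramified at $p$. It takes values in a pro-$p$ group, and class field theory shows that it has finite order. As $R'$ is a domain of characteristic $p$, the ratio is trivial. Thus $\Spf R'$ maps to the stacks of determinant $\chi$. It lands in substacks of finite type, and hence in the reduced substacks. By Theorem \ref{thm:egpz}, $R'$ is a quotient of a finite $\cO$-algebra. Being killed by $p$, it is finite.

By Theorem \ref{thm:local}, the points of $R$ defined by our lifts are covered by finitely many balls of radius $p^{-m}$. Two points in the same ball give isomorphic representations modulo $p^m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hilbert}]
Take $S$ to contain the places dividing $\mathfrak{n}$. For $v\mid p$, the local component of $f$ has conductor exponent at most one, so its Weil--Deligne representation is tame. By local--global compatibility (\cite{Ski09}), $\rho_f$ is tamely semistable at $v$. Part 1 follows from Theorem \ref{thm:global} by taking traces of Frobenius elements. For part 2, choose one newform for each of the finitely many systems.
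\end{proof}

\end{document}
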